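# Almost Ergodic Nosé-Thermostated Oscillators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H(q,p)=\frac12p^2+V(q)$, where $V$ is smooth and grows exponentially at both ends of the line; $V=\cosh q$ is an example. For every sufficiently large thermostat mass, the Nosé–Hoover flow of $H$ is shown to have an ergodic component, with positive Lyapunov exponent, whose Gibbs measure tends to $1$ in the infinite temperature limit. For every mass, a bounded number of such components carry asymptotically all of the measure, and the metric entropy is asymptotic to an explicit multiple of $\sqrt T\,\log\log T/\log T$. These results go in the opposite direction to the KAM theorems of Legoll, Luskin & Moeckel and of Butler.

## 1. Introduction

The purpose of Nosé's thermostat [12] is to obtain canonical averages from one deterministic orbit. For $H=\frac12p^2+V(q)$, in the variables of Hoover [9], it is the system
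$$\dot q=p,\qquad \dot p=-V'(q)-\xi p,\qquad M\dot\xi=p^2-T,\tag{1}$$
where $T$ is the temperature and $M$ is the thermostat mass. The flow preserves the Gibbs probability measure $\nu_T$, whose density is proportional to $\exp(-(H+\frac12M\xi^2)/T)$. Orbit averages agree with Gibbs averages only to the extent that $\nu_T$ is ergodic.

### 1.1. Invariant tori & ergodicity

The rigorous literature mainly describes how ergodicity fails. Legoll, Luskin and Moeckel find invariant tori when $M$ is large and $T$ is fixed [10, 11]. Butler finds them for periodic potentials when $T$ is large and $M$ is fixed [2, 3], and for wider classes of thermostats and integrable systems [4, 6]. The conclusion of [3] asks how entropy is generated near the infinite temperature limit.

Chaotic seas have been seen numerically since the work of Posch, Hoover and Vesely [14], and horseshoes are constructed in [5]. Horseshoes have measure zero, however. We know of no earlier proof, for any potential, that (1) has positive metric entropy or an ergodic component of positive measure.

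### 1.2. The high-temperature limit

Say that $V\in C^\infty(\mathbf R)$ has *exponential walls* with rates $a,b>0$ if there are $A_\pm>0$ such that, for $0\le j\le8$,
$$\lim_{q\to+\infty}e^{-aq}V^{(j)}(q)=a^jA_+,\qquad \lim_{q\to-\infty}e^{bq}V^{(j)}(q)=(-b)^jA_-.$$
The two-particle periodic Toda potential $\cosh q$ is an example. So is any polynomial plus any positive multiple of $\cosh q$. The potential is unrestricted on compact sets.

**Theorem 1.1.** *There is an absolute constant $M_0$ with the following property. Let $V$ have exponential walls with rates $a,b$, and fix $M\ge M_0/\max(a,b)^2$. For all large $T$, the flow (1) has an ergodic component $\mathcal C_T$ with a positive Lyapunov exponent, and*
$$\lim_{T\to\infty}\nu_T(\mathcal C_T)=1.$$
*For arbitrary $M>0$ and $a>0$, the same holds for all $b$ outside a countable set that depends only on $M$ and $a$.*

For almost every initial condition in $\mathcal C_T$, the orbit average of a bounded observable $\varphi$ therefore differs from its Gibbs average by at most $2\|\varphi\|_\infty(1-\nu_T(\mathcal C_T))$. In this limit the unmodified thermostat does what it was designed to do, with only one degree of freedom.

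### 1.3. Entropy

The second theorem has no restriction on the parameters.

**Theorem 1.2.** *Let $V$ have exponential walls with rates $a,b$, and fix any $M>0$. There is an integer $k=k(a,b,M)$ such that at most $k$ ergodic components of (1), each with a positive Lyapunov exponent, have total Gibbs measure tending to $1$ as $T\to\infty$. The Kolmogorov–Sinai entropy of the flow with respect to $\nu_T$ satisfies*
$$h(T)\sim\frac{ab}{a+b}\sqrt{\frac{2T}{\pi}}\;\frac{\log\log T}{\log T}.$$

### 1.4. Strong twists & the standard map

At high temperature the particle flies almost freely between two walls whose separation is of order $\log T$. The thermostated free particle is integrable and has twist, which is the source of the tori in [2, 3]. Over a long flight, the same twist amplifies the effect of each collision with a wall. The return map is a scattering map composed with a very strong twist. Like the standard map at large parameter, it expands strongly on most of its domain and folds on the rest.

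Positive metric entropy for the standard map at large parameter was proven recently by OpenAI [13], together with a hyperbolic ergodic component of positive area. Slijepčević [15] obtains the logarithmic growth of the entropy. The strategy of sections 4–6 is that of [13]. One tracks the deficit from maximal growth, excludes long cancellations by comparing matched expansion scales, proves a product estimate across rapidly expanding "bridges", and sums a capped deficit over dyadic scales.

The theorems of [13, 15] do not apply to (1), and none is used here. Four things change:

- The scattering map has no formula. Cancellations are excluded by an argument that uses only analyticity and the sign of the twist.
- The phase space is non-compact, and the derivatives are unbounded.
- The multiscale argument takes the form of a quadratic recursion.
- The ergodic component is shown to have nearly full measure.

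The resulting statement about maps is Theorem 2.1. Theorems 1.1 and 1.2 are deduced from it in section 3.

## 2. Terminology and Notation

An *ergodic component* is an invariant set of positive measure on which the dynamics is ergodic.

Let $\Omega$ be the disjoint union of two copies of the disc $\{\zeta\in\mathbf C:\pi|\zeta|^2<J_*\}$. Write $\zeta=\sqrt{J/\pi}\,e^{2\pi i\theta}$, and let $\mu$ be normalized area. A map is *symplectic* if it preserves $d\theta\wedge dJ$. A *circle* is a curve $J=\text{const}>0$ in one of the discs. A symplectic diffeomorphism of $\Omega$ *preserves* a circle if it maps it onto a circle, which necessarily has the same $J$.

The *size* of a map at a point is the infimum of the $\Lambda\ge2$ such that the map is defined on the ball of radius $1/\Lambda$ about the point, with derivatives of orders $1,\dots,6$ bounded there by $\Lambda$. On $\Omega$, sizes refer to the coordinates $(\theta,J)$. The size of a composition is at most a fixed power of the product of the sizes. The size of an inverse is controlled in the same way by the size and the reciprocal of the Jacobian.

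Consider the maps
$$f=f_L=\Phi\circ S_L\circ\Phi,\qquad \Phi(\theta,J)=(\theta+L\omega(J),J),$$
under the following hypotheses.

- **(H1)** $\omega$ is real-analytic and strictly monotone on $[0,J_*)$.
- **(H2)** $S$ is a real-analytic symplectic diffeomorphism of $\Omega$ that exchanges the discs and preserves only finitely many circles.
- **(H3)** $S_L$ is a symplectic diffeomorphism between open sets of full measure, and $S_L\to S$ in $C^6$ on compact sets as $L\to\infty$. The logarithms of the sizes of $S_L$ and of $\omega\circ J$ have $\mu$-integrals bounded independently of $L$.

A *barrier* is a value of $J$ at which $S$ preserves both circles. The barriers divide $(0,J_*)$ into finitely many intervals. A *band* is the union of the two annuli over one of these intervals.

**Theorem 2.1.** *Assume (H1)–(H3). For each band $B$ and all large $L$, the map $f_L$ has an ergodic component $\mathcal C_L$ with positive Lyapunov exponent, and $\mu(B\setminus\mathcal C_L)\to0$. The top Lyapunov exponent of $f_L$, divided by $\log L$, tends to $1$ in $L^1(\mu)$.*

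## 3. The Rescaled Thermostat

Define $q_0$ and $L$ by $A_+e^{a(q_0+L)}=T=A_-e^{-b(q_0-L)}$. Then
$$L=\frac{a+b}{2ab}\log T+O(1).$$
Move the origin to $q_0$, divide $p$ and $\xi$ by $\sqrt T$, and multiply time by $\sqrt T$. With $v(q)=V(q_0+q)/T$, the system becomes
$$\dot q=p,\qquad\dot p=-v'(q)-\xi p,\qquad M\dot\xi=p^2-1.\tag{2}$$
Put $\bar v=e^{a(q-L)}+e^{-b(q+L)}$. Uniformly in $T\ge1$,
$$|v^{(j)}|\le C\bar v\quad(j\le8),\qquad v\ge\tfrac12\bar v-C.\tag{3}$$
Also, $v(L+q)\to e^{aq}$ and $v(-L-q)\to e^{bq}$ in $C^8$ on compact sets.

The functions $E=\frac12p^2+v+\frac12M\xi^2$ and $P=pe^{-E}$ satisfy
$$\dot E=-\xi,\qquad \dot P=-v'e^{-E}.\tag{4}$$
In particular $E=O(1+t^2)$ along each orbit, and the flow is complete.

### 3.1. The Thermostated Free Particle

Let $v=0$, and use the distance travelled as the independent variable. Then $(|p|,\xi)$ moves along the level curves of
$$E_0=\tfrac12(p^2+M\xi^2-1)-\log|p|\ \ge0.$$
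This function is proper on the half-plane. Its only critical point is a non-degenerate minimum at $(1,0)$. The motion preserves the flux form $|p|e^{-(p^2+M\xi^2)/2}\,d|p|\wedge d\xi$, which has finite total mass $J_*$. Analytic action-angle variables for this form identify the two half-planes $\pm p>0$ with $\Omega$. Free flight over a distance $L$ becomes the twist $\Phi$.

In Nosé's variables this is planar motion in a logarithmic central potential [3, Lemma 4.1]. The polar angle is $q/\sqrt M$ and the angular momentum is proportional to $P$. Hence $1/(2\omega\sqrt M)$ is the apsidal angle. Castelli [7] proves that, for the logarithmic potential, the apsidal angle is a monotone function of the angular momentum at fixed energy. It is analytic, and its limits at the two ends are $\pi/2$ and $\pi/\sqrt2$. So (H1) holds.

### 3.2. Scattering by One Wall

Take $v=e^{aq}$. Multiply $q$ and $t$ by $a$, and put $\eta=\sqrt M\xi$ and $\varepsilon=1/(a\sqrt M)$. Then
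$$\dot q=p,\qquad\dot p=-e^q-\varepsilon\eta p,\qquad\dot\eta=\varepsilon(p^2-1).\tag{5}$$
The involution $(q,p,\eta)\mapsto(q,-p,-\eta)$ reverses time.

**Lemma 3.1.** *Every orbit of (5) has exactly one turning point $p=0$. In both directions of time it tends to $q=-\infty$ and is asymptotic to a free orbit. The incoming and the outgoing free orbits each parameterize the space of orbits by a real-analytic diffeomorphism, which depends analytically on $\varepsilon$.*

*Proof.* By (4), $P$ is strictly decreasing. Suppose that $p>0$ for all $t\ge0$. Since $\dot\eta\ge-\varepsilon$,
$$P(t)\ge\int_t^\infty e^{q-E}\,dt'\ge e^{q(t)-E(t)}\int_0^\infty e^{\varepsilon\eta(t)s-\varepsilon^2s^2/2}\,ds.$$
Thus $\dot q\ge ce^q/(1+|\eta|)\ge c'e^q/(1+t)$, which contradicts completeness. By reversal, every orbit turns exactly once. Away from the turning point $|P|$ increases. So $(|p|,\eta)$ stays in a compact subset of the half-plane, and $q\to-\infty$.

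With $q$ as the independent variable, the equation for $\zeta$ is the free equation plus $e^q$ times an analytic vector field. The linearized free flow grows at most linearly, so the asymptotic free orbit exists. Conversely, variation of constants about a given free orbit is a contraction on exponentially decaying functions on $q\le q_1$, for $q_1\ll0$. This gives a unique orbit with that asymptote, and the correspondence is a local diffeomorphism.

For analyticity, let the datum $\zeta$ be complex and close to a real $\zeta_0$. Run the same contraction on the ray
$$q=q_1-s\,\omega(J(\zeta_0))/\omega(J(\zeta)),\qquad s\ge0.$$
Along this ray the free orbit rotates through real angles, so it stays near the real disc. Also $|e^q|\le e^{q_1-s/2}$. The contraction is therefore uniform and holomorphic in $\zeta$, and likewise in $\varepsilon$. ∎

The passage from the incoming to the outgoing free orbit, both evaluated at $q=0$, is the scattering map of the wall. The two walls together define a real-analytic diffeomorphism $S$ of $\Omega$ that exchanges the discs. It is symplectic because the flow preserves flux.

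Label an orbit by the values $(H_*,\eta_*)$ of $(e^q,\eta)$ at its turning point. Let $P_\pm(H_*,\eta_*)$ be the limits of $|P|$ as $t\to\pm\infty$. By reversal, $P_-(H_*,\eta_*)=P_+(H_*,-\eta_*)$. Circles correspond to level curves of $P_-$, and a circle is preserved exactly when $P_+=P_-$ on its level curve.

**Lemma 3.2.**
1. *For each $\varepsilon$, the wall preserves finitely many circles.*
2. *For all sufficiently small $\varepsilon$, it preserves none.*
3. *The circle at a given level of $P_-$ is preserved for at most countably many $\varepsilon$.*

*Proof.* **Shallow collisions.** Let $\eta_*=\pm1$, let $\varepsilon$ be bounded, and let $\delta=H_*/\varepsilon\to0$ with $\delta\le\varepsilon^4$. We claim that, uniformly,
$$\frac{P_+}{\delta}=\int_{-\infty}^{\eta_*}e^{-x^2/2}\,dx+\frac{\sqrt{2\pi}}{e^{\pi/\varepsilon}-1}+o(1).\tag{6}$$
Put $u=-p$ and $R^2=\log(1/\delta)$. From time $1/\varepsilon$ on, $|P|\ge c\delta$. As long as $|P|\le C\delta$, we then have
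$$u^2+\eta^2=2R^2+2\log u+O(1).$$
The orbit alternates between two phases.

While $u\le\sqrt\delta$, we have $\dot\eta=-\varepsilon(1+o(1))$. Such a phase ends with $\eta\sim-R$. It starts with $\eta=\eta_*$ the first time, and with $\eta\sim R$ afterwards. The displacement during it is $O(R\sqrt\delta/\varepsilon)=o(1)$. By (4), $|P|$ gains $e^q\varepsilon^{-1}(\int e^{-\eta^2/2}\,d\eta+o(1))$.

While $u\ge\sqrt\delta$, use $x=-\varepsilon q$ as the independent variable:
$$du/dx=-\eta+O(\sqrt\delta),\qquad d\eta/dx=u-1/u.$$
On the parts where $u\le1$ we have $|\eta|\ge R/2$, so $x$ changes by $O(1/R)$. On the part where $u\ge1$, the vector $(u,\eta)/R$ makes a half turn of a unit-speed rotation, up to $o(1)$. Hence $q$ decreases by $(\pi+o(1))/\varepsilon$. This phase lasts for time $O(R/\varepsilon)$, with $e^{-E}=O(\sqrt\delta)$ throughout. So $|P|$ gains only $o(e^q/\varepsilon)$.

Summing the geometric series shows that the bound $|P|\le C\delta$ persists, and proves (6).

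By (6), $P_+\ne P_-$ on these orbits. By continuity, they realize all levels $P_-\le c\min(1,\varepsilon^4)$. So no such level is preserved, and $P_+-P_-\not\equiv0$. By analyticity along diameters, preserved circles cannot accumulate at a circle or at the centre. This proves (1).

**Fast collisions.** Put $H=\frac12p^2+e^q$. The function $\frac12\log(2H)-E$ has derivative $\varepsilon\eta e^q/H$ and tends to $\log P_\pm$. Thus
$$\Psi:=\varepsilon^{-1}\log(P_+/P_-)=\int_{-\infty}^\infty\frac{\eta e^q}{H}\,dt.$$
Let $\varepsilon\to0$, with $H_*\in[\frac14,1]$ and $|\eta_*|\le\varepsilon^{-1/5}$. For $|t|\le\varepsilon^{-1/2}$ we have $\eta=\eta_*+o(1)$ and $H=H_*+o(1)$, and so $e^q\le Ce^{-|t|/2}$. For larger $|t|$ we have $|p|\ge|P|\ge\exp(-\varepsilon^{-2/5})$. These times contribute at most $C\exp(4\varepsilon^{-2/5}-\frac12\varepsilon^{-1/2})$ to the integral. Therefore
$$\Psi=\eta_*\big(k(H_*)+o(1)\big)+o(1),\qquad \log P_-=\tfrac12\log(2H_*)-H_*-\tfrac12\eta_*^2+o(1),$$
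where $k>0$ is the integral of $e^q/H$ at $\varepsilon=0$.

For $|\eta_*|\le1$, the convergence of $\Psi$ holds in $C^1$. Indeed, $p$ and $\eta$ are then bounded and $e^q\le Ce^{-c|t|}$ for all $t$, while solutions of the variational equation grow no faster than $Ce^{c|t|/2}$ for small $\varepsilon$. Since $\Psi$ is odd in $\eta_*$, it follows that $\Psi\neq0$ for $0<|\eta_*|\le\varepsilon^{-1/5}$.

The function $P_-$ has an interior local maximum in this rectangle. That point must be its only critical point, the centre of the disc. So every level curve with $P_-\ge\exp(-\frac12\varepsilon^{-2/5})$ meets the interior of the rectangle. As a closed analytic curve, it meets it at points with $\eta_*\ne0$, and so it is not preserved. For small $\varepsilon$, the shallow collisions cover all remaining levels. This proves (2).

Finally, fix a level. Its level curves for $\varepsilon\in(0,\infty)$ form a connected analytic surface. By (2), $P_+-P_-$ does not vanish identically on that surface. So it vanishes on only a discrete set of the curves, which proves (3). ∎

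Thus (H2) holds. Under either hypothesis of Theorem 1.1 there is no barrier, and $\Omega$ is the only band.

### 3.3. The Return Map

Let $f$ be the first-return map of (2) to $\{q=0,\ p\ne0\}\cong\Omega$, and put $S_L=\Phi^{-1}f\Phi^{-1}$. By recurrence and conservation of flux, these are symplectic diffeomorphisms between open sets of full measure. Define
$$d=L-|q|,\qquad\mathcal E=1+E_0+|\log E_0|,\qquad\Gamma=1+|p|+|\xi|+\bar v.$$
All moments of $\mathcal E$ are finite, both for $\mu$ and for the Gaussian law of $(p,\xi)$. Call a point *free* if $d\ge C_*\mathcal E^2$, where $C_*$ is a large constant. By (3),
$$\int_{\text{not free}}\Gamma e^{-E}\,dq\,dp\,d\xi\le C\quad\text{uniformly in }L.\tag{7}$$

**Lemma 3.3.** *(H3) holds. Moreover, the orbit of a free point, followed towards $q=0$, reaches the section, and $\mathcal E$ changes by at most $1$ on the way.*

*Proof.* Use the coordinates $x=(\theta\pm\omega(J)d,J)$, with the plus sign when $d$ is decreasing. In these coordinates $S_L$ is the passage from the section back to the section. The derivative of $x$ with respect to $d$ is $v'$ times a vector field whose $C^6$ norm on compact sets is $O((1+d)^7)$. By (3), flight through the region $d\ge d_0$ is $C^6$-close to the identity for large $d_0$, uniformly in $L$. In the remaining region the equations converge to those of one wall. Hence $S_L\to S$.

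For the global bound, note that $C\Gamma$ bounds the derivatives of the vector field on unit balls. By Gronwall's inequality and the implicit function theorem, the logarithm of the size of a passage between two transversals is at most
$$C\Big(1+\int\Gamma\,dt+\sum_{\text{ends}}\big(\log\Gamma+|\log(\text{transverse speed})|\big)\Big).\tag{8}$$

Apply this first to the free flow, with $\Gamma=1+|p|+|\xi|$ and the transversal $\{\xi=0,\ |p|>1\}$. Here $\Gamma\le C\sqrt{\mathcal E}$. The period is $\oint p^2dt\le\max|p|/\omega\le C\sqrt{\mathcal E}$. The Jacobian of the action-angle map is $|P|=e^{-E_0-1/2}$. It follows that the action-angle map, its inverse and $\omega\circ J$ have size at most $e^{C\mathcal E^2}$. The same bound holds for their seventh derivatives.

So the vector field above has $C^6$ norm at most $(1+d)^7e^{C\mathcal E^2}$ on a $J$-neighbourhood of radius $e^{-C\mathcal E^2}$. If $C_*$ is large, the flight between a free point and the section stays in this neighbourhood and is $C^6$-close to the identity. This gives the second assertion.

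Now consider an excursion from the section. Let $w_1$ be its last free point with $d$ decreasing, or its initial point if there is none. Let $w_2$ be its first free point with $d$ increasing, or its final point if there is none. By the second assertion, $w_1$ precedes $w_2$ and no point between them is free. At both points $d\le C_*\mathcal E^2$. Compose the two flights, the coordinate changes at $w_1$ and $w_2$, and the middle passage. By (8),
$$\log\operatorname{size}(S_L)(x)\le C\Big(\mathcal E(x)^2+\mathcal E(S_Lx)^2+\int_{w_1}^{w_2}\Gamma\,dt\Big).$$
Distinct excursions are disjoint, and flux times $dt$ is $e^{-E}dq\,dp\,d\xi$. So (7) bounds the $\mu$-integral of the last term. ∎

### 3.4. The High-Temperature Limit

*Proof of Theorems 1.1 and 1.2.* Apply Theorem 2.1, and let $k$ be the number of bands. The orbits through an ergodic component of $f$ form an ergodic component of the flow. Let $N\subset\Omega$ be the complement of the components given by Theorem 2.1, so that $\mu(N)\to0$.

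The total mass of $e^{-E}$ is asymptotic to $4\pi L/\sqrt M$. By (7), the points that are not free have Gibbs measure $O(1/L)$. A free point with $\mathcal E\le n$ is within time $C_nL$ of the section. So the free points with $\mathcal E\le n$ on orbits through $N$ have measure at most $C_n'\mu(N)$. Letting $L\to\infty$ and then $n\to\infty$ proves the assertions about measure.

Comparison at returns to a compact part of the section shows that the exponents of the flow are $\lambda,0,-\lambda$. Here $\lambda$ is the top exponent of $f$ divided by the mean return time. Orbits that miss the section contain no free point, so by (7) their exponents have integral $O(1/L)$. The total flux through the section is asymptotic to $2\sqrt{2\pi/M}$. Hence the integral of the sum of the positive exponents of (2) is
$$(1+o(1))\frac{\log L}{L\sqrt{2\pi}}.$$

This integral equals the entropy, by Biskamp's version of Pesin's formula [1]. That formula holds for a $C^2$ diffeomorphism $F$ of $\mathbf R^d$ with an absolutely continuous invariant probability measure, under the following condition. The suprema over the unit ball about a point of
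$$\log^+\|DF^n\|\ \ (n\ge1),\qquad\log^+\|D^2F\|,\qquad\log^+\|DF^{-1}\circ F\|,\qquad\log^+\|D^2F^{-1}\circ F\|$$
must be integrable. (The hypotheses on second derivatives are written with $\log$ in [1], where they serve as upper bounds.) For the time-one map of (2), Gronwall's inequality bounds all of them by $C_n(1+|E|)$.

Multiplying by $\sqrt T$ and substituting the value of $L$ gives the formula for $h(T)$. ∎

## 4. Finite-Time Hyperbolicity

Sections 4–6 prove Theorem 2.1. From now on, norms, balls and derivatives of $f$ refer to the *scaled* coordinates $(\theta,LJ)$, unless they are called unscaled. Write
$$z_j=f^jz,\qquad x_j=(\Theta_j,J_j)=\Phi z_j,\qquad\text{so that}\quad x_{j+1}=\Phi^2S_Lx_j.$$
The inverse of $f$ has the same form as $f$, with $-\omega$ and $S_L^{-1}$. A tilde marks the objects attached to it. Every estimate below also holds for $f^{-1}$. Probabilities and expectations $\mathbf E$ refer to $\mu$.

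### 4.1. The Deficit

On each disc, put
$$y=\omega\circ J\circ S,\qquad\rho=y_J/y_\theta,\qquad\mathcal N(J)=\int_0^1y_\theta^2\,d\theta.$$
The function $\mathcal N$ is analytic. It is not identically zero, by (H2), and it tends to $0$ as $J\to0$. So $\mathcal N'$ has isolated zeros. Since $\int y_\theta y_{\theta\theta}\,d\theta=0$,
$$\mathcal N'(J)\ne0\ \Longrightarrow\ y_{\theta J}\text{ is not a constant multiple of }y_{\theta\theta}\text{ on the circle}.\tag{9}$$
In particular, $\rho$ is not constant on such a circle.

Let $G_0$ be the set of $x$ such that $J,\omega',y_\theta,\mathcal N'$ are non-zero at $x$ and $J,\omega',\tilde y_\theta,\tilde{\mathcal N}'$ are non-zero at $Sx$. It is open and has full measure. When $x_j$ lies in a compact subset of $G_0$,
$$d\Theta_{j+1}=2L\omega'(J_{j+1})\,dJ_{j+1}+O(1)=2L(dy+o(1))\quad\text{(unscaled)}.\tag{10}$$
In scaled norms, $Df$ is then $O(1)$ plus a vector of length $\asymp L$ times $d\Theta$. Along any fixed number $k$ of such steps, $\|Df^k\|\asymp L^k$.

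Let $\delta>0$. Fix a Lipschitz function $\chi:\Omega\to[0,1]$ that equals $1$ outside a compact set $G\subset G_0$ and has mean at most $\delta$ on each band.

Below, $o(1)$ refers to $L\to\infty$ with $\chi$ fixed, uniformly over orbits and time intervals. Multiplicative constants in estimates of norms may depend on $\chi$. Constants in exponents of $L$ are absolute.

Let $r(z)$ be the supremum of the $r\le\frac12$ such that $f^{\pm1}$ are defined on the $r$-ball about $z$, with derivatives of orders $1,\dots,6$ bounded there by $L/r$. This function is $1$-Lipschitz. By (H3), $\int\log(1/r)\,d\mu$ is bounded in $L$. Define the weight
$$w_j=\chi(x_j)+2\log_L\frac1{r(z_j)\,r(z_{j+1})}.$$
The derivatives of $f$ near $z_j$, and of $f^{-1}$ near $z_{j+1}$, are at most $L^{1+w_j/2}$ on balls of radius $L^{-w_j/2}$. If $w_j<1$, then $x_j\in G$.

Let $A_{\alpha,\gamma}=Df^{\gamma-\alpha}(z_\alpha)\in SL_2(\mathbf R)$. For an integer interval $I=[\alpha,\gamma]$ of length $|I|=\gamma-\alpha$, put
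$$d(I)=\log_L\|A_{\alpha,\gamma}\|,\qquad w(I)=\sum_{\alpha\le j<\gamma}w_j,$$
$$D(I)=|I|+w(I)-d(I),\qquad u(I)=D(I)/|I|.$$
The *deficit* $D$ is non-negative and superadditive, and
$$w(I)\le2D(I),\qquad\big|d(I)-|I|\big|\le D(I)\le|I|+w(I).$$
The *loss* at $\beta\in[\alpha,\gamma]$ is
$$\Delta(\alpha,\beta,\gamma)=d(\alpha,\beta)+d(\beta,\gamma)-d(\alpha,\gamma)=D(\alpha,\gamma)-D(\alpha,\beta)-D(\beta,\gamma).$$
It is at most $2\min(d(\alpha,\beta),d(\beta,\gamma))$.

Let $\ell(A)$ be the line most contracted by $A\in SL_2(\mathbf R)$. The singular value decomposition gives
$$\sin\angle(\ell(A),\ell(B))\le\frac{\|BA^{-1}\|}{\|A\|\|B\|}\le\sin\angle(\ell(A),\ell(B))+\|A\|^{-2}+\|B\|^{-2}.\tag{11}$$

**Lemma 4.1.** *Let $n\ge1$ and $[\beta-n,\beta+n]\subset[\alpha,\gamma]$. Suppose that every subinterval of $[\alpha,\gamma]$ with endpoint $\beta$ and length at least $n$ has $u\le1/100$. If $\Delta_n=\Delta(\beta-n,\beta,\beta+n)\le n$, then $\Delta(\alpha,\beta,\gamma)\le\Delta_n+o(1)$.*

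*Proof.* By (11), the sine of the angle between the two lines $\ell(A_{\beta,\beta\pm n})$ is at least $L^{-\Delta_n}-2L^{-1.98n}$. When the length on either side increases from $j\ge n$ to $j+1$, the corresponding line turns by $O(L^{-1.95j})$. So the final sine is at least $\frac12L^{-\Delta_n}$. Apply (11) again. ∎

### 4.2. Regular Times

Fix absolute constants $0<\varepsilon_1\ll\varepsilon_0\ll1$. A time $i\in I$ is *regular in $I$* if every subinterval of $I$ that contains $i$ has $u<\varepsilon_0$. By Vitali's covering lemma and superadditivity,
$$\#\{\text{times not regular in }I\}\le CD(I)/\varepsilon_0.\tag{12}$$
Given a regular time $i$, write $\langle j\rangle=|j-i|+1$. The steps of $I$ satisfy $w_j\le2\varepsilon_0\langle j\rangle$. In particular, those with $|j-i|\le100$ have $x_j\in G$.

**Lemma 4.2.** *Let $i$ be regular in $I$, and let $\alpha\le\beta\le\gamma$ lie in $I$.*

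1. *$\Delta(\alpha,\beta,\gamma)\le C\varepsilon_0\langle\beta\rangle$. If $\beta=i$, the loss is $o(1)$.*
2. *Suppose that another orbit lies within $L^{-\langle j\rangle/10}$ of $z_j$ for $\alpha\le j<\gamma$. Then its derivative from time $\alpha$ to time $\gamma$ is $A_{\alpha,\gamma}+o(\|A_{\alpha,\gamma}\|)$.*

*Proof.* An interval of length $j$ that contains $\beta$ has $D\le\varepsilon_0(j+\langle\beta\rangle)$. Put $n=\lceil200\varepsilon_0\langle\beta\rangle\rceil$. If one side of $\beta$ is shorter than $n$, use the trivial bound on the loss. Otherwise Lemma 4.1 applies, with $\Delta_n\le\varepsilon_0(2n+\langle\beta\rangle)$. When $\beta=i$ we have $n=1$, and $\Delta_1=o(1)$ by (10).

For (2), the $j$-th factor of the product changes by at most $\|A_{j,j+1}\|L^{(C\varepsilon_0-1/10)\langle j\rangle}$. Expand the perturbed product, and apply (1) at both ends of each perturbed factor. The relative error is at most
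$$\prod_j\big(1+L^{(C'\varepsilon_0-1/10)\langle j\rangle}\big)-1=o(1).\qquad∎$$

### 4.3. Local Product Structure

The functions $(y^-,y^+)=(\omega\circ J,\,y)$ are local coordinates on $G_0$. A *rectangle* is a square $R$ in these coordinates such that the concentric square $3R$ lies compactly in a coordinate patch of $G_0$.

**Lemma 4.3.** *Let $0$ be regular in $[-n_-,n_+]$, where $n_\pm\ge5$, and let $x_0\in R$. Through $x_0$ there is an $s$-arc: a graph over $y^-$, of slope $o(1)$, that crosses $2R$. The orbits of its points lie within $L^{-j/5}$ of $z_j$ for $2\le j\le n_+$. There is a corresponding $u$-arc, a graph over $y^+$, for $f^{-1}$.*

*If $E_1,E_2$ are Borel sets of such points, and $E_1^s,E_2^u$ are the unions of their arcs, then*
$$\mu(E_1^s\cap E_2^u)\asymp\mu(E_1^s)\,\mu(E_2^u),\tag{13}$$
*with constants that depend only on $R$.*

*Proof.* Put $n=n_+$. Choose $h\in\{\theta,LJ\}$ with $|dh\circ A_{2,n}|>\frac12\|A_{2,n}\|$. Follow the level curve of $Y=h\circ f^n$ from $x_0$, at unit unscaled speed. Continue as long as it stays in $3R$, its first image stays within unscaled distance $L^{-1/2}$ of $x_1$, and the stated bounds hold. Let $\eta_j$ be the pull-back of $dh$ to time $j$.

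By Lemma 4.2, $\eta_2$ is constant up to a relative error $o(1)$, and
$$|\eta_j|\le|\eta_2|\,L^{2-j+C\varepsilon_0\langle j\rangle}\qquad(j\ge2).$$
Since $\eta_2=\eta_3\circ Df$ and $|\eta_3|=o(|\eta_2|)$, we get $\eta_2=c\,(d\Theta+o(1))$ for a constant $c$. Two applications of (10) give, in unscaled norms,
$$\eta_1=2Lc\,(dy+o(1)),\qquad \eta_0=4L^2c\,y_\theta(x_1)\,(dy^++o(1)).$$
The maps transport the Hamiltonian vector field of $Y$. So the image curve has unscaled speed $O(1/L)$ at time $1$. At time $j\ge2$ it has scaled speed
$$O\big(|\eta_j|/(L|\eta_2|)\big)\le L^{1-j+C\varepsilon_0\langle j\rangle}.$$
These estimates improve the assumed bounds, so the arc crosses $2R$. The same argument for $f^{-1}$ gives an arc through $S_Lx_0$, and its preimage under $S_L$ is the $u$-arc.

For (13), split each set according to the choice of $h$. The $s$-arcs are then level curves of one smooth function. They are leaves of a foliation of an open set, because regularity in a finite interval is an open condition. The derivative of the holonomy is a ratio of two values of $\partial Y/\partial y^+$ on one arc, so it is $1+o(1)$. The same holds for the $u$-arcs. Each $s$-arc meets each $u$-arc exactly once. Hence the intercepts of the two arcs with the axes of $R$ are coordinates on $E_1^s\cap E_2^u$, with Jacobian $1+o(1)$. ∎

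Put $K=512$.

**Proposition 4.4.** *Let $I_0,\dots,I_{k+1}$ be consecutive intervals of length $m$, where $k\ge K$, and let $B=I_1\cup\dots\cup I_k$. Write $u_j=\min(u(I_j),1)$. Let $\varphi=\varphi(u_j,u_{j+1})$, for some $j\le k/4$, and $\psi=\psi(u_{k+1})$ be Lipschitz functions with values in $[0,1]$. For large $L$,*
$$\mathbf E[\varphi\psi;\ u(B)\le\varepsilon_1]\le C_G\,(\mathbf E\varphi+L^{-m})(\mathbf E\psi+L^{-m}),$$
*where $C_G$ depends only on $G$ and the Lipschitz constants.*

*Proof.* First suppose that two orbits are within $L^{-20m}$ at an endpoint of an interval of length $m$. Then their values of $\min(u,1)$ on it differ by at most $L^{-m}$. Indeed, if either has $u<1$, then along it $w(I)\le2m$, $r\ge L^{-m}$, and the product of the derivative bounds is at most $L^{2m}$.

If $u(B)\le\varepsilon_1$, then by (12) at least half of the times in the third quarter of $B$ are regular in $B$. By averaging, it suffices to bound $\mathbf E[\varphi\psi;\ i\text{ regular},\ x_i\in R]$. Here $i$ is one such time, and $R$ is one of finitely many rectangles that cover $G$.

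Shift $i$ to $0$. The relevant endpoints of $I_j$, $I_{j+1}$ and $I_{k+1}$ lie in $B$, at distance at least $100m$ from $0$. Let $E$ be the part of the event on which $\varphi>s$ and $\psi>t$. By Lemma 4.3 and the first paragraph,
$$E^u\subset\{\varphi>s-CL^{-m}\},\qquad E^s\subset\{\psi>t-CL^{-m}\}.$$
Since $E\subset E^s\cap E^u$, apply (13) and integrate over $s,t\in[0,1]$. ∎

## 5. Cancellations

Let $\mathcal X_n$ be the set of $z$ for which
$$D(-n,0)\le\varepsilon_1n,\qquad D(0,n)\le\varepsilon_1n,\qquad\Delta(-n,0,n)\ge n.$$

**Proposition 5.1.** *There is an absolute $n_1$ such that, for all large $L$, one has $\mu(\mathcal X_n)\le2^{-n}$ for every $n\ge n_1$.*

The proof occupies this section.

### 5.1. Reduction to One Scale

Put $\Lambda_l=\|A_{0,l}\|$ and $\tilde\Lambda_l=\|A_{0,-l}\|$. On $\mathcal X_n$, inequality (11) shows that the lines $\ell(A_{0,\pm l})$ with $n/100\le l\le n$ are within $o(1)$ of one another. The two lines $\ell(A_{0,\pm n})$ are within $O(L^{-n})$.

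Split $\mathcal X_n$ into two parts, so that on each a fixed coordinate direction $e_1$ makes an angle of at least $\pi/4$ with $\ell(A_{0,n})$. Complete $e_1$ to a positive orthonormal frame $(e_1,e_2)$. By Fubini's theorem, we may work with one part and one coordinate line in the direction $e_1$. Let $t$ be arclength on this line, and let a dot denote $d/dt$. At the points under study, $|\dot z_l|\asymp\Lambda_l$ for $n/100\le l\le n$. Define $s$ and $\tilde s$ by
$$\ell(A_{0,n})=\mathbf R(e_2-se_1),\qquad\ell(A_{0,-n})=\mathbf R(e_2-\tilde se_1).$$
Then
$$s-\tilde s=O(L^{-n}).\tag{14}$$

For an integer $k\in[n/10,n/5]$, let $E_k$ be the set of these points that have the following two properties, together with their backward analogues:

- some $l\in[0,n]$ has $|\log_L\Lambda_l-k|\le1$;
- every $l\in[0,n]$ with $|\log_L\Lambda_l-k|\le10$ is regular in $[0,n]$.

The increments of $\log_L\Lambda_l$ that exceed $2$ have total at most $w(0,n)\le2\varepsilon_1n$. Each irregular time excludes at most $21$ values of $k$. So, by (12), every point under study lies in $E_k$ for at least $n/20$ values of $k$.

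Let $b_k$ be the largest power of $2$ not exceeding $L^{-k}$.

**Claim.** *Let $\eta>0$. If $L$ is large, then in every dyadic interval of length $b_{k-10}$, the dyadic subintervals of length $b_{k+10}$ that meet $E_k$ form a proportion at most $\eta$.*

Each point has at least $n/400$ admissible values of $k$ that are congruent modulo $20$. Summing over the possible sets of values, the Claim gives
$$\mu(\mathcal X_n)\le4\cdot2^n\eta^{n/400}.$$
For small $\eta$, this proves the proposition.

Suppose that the Claim fails along a sequence $L\to\infty$, with $n$, $k$ and the line allowed to vary. Let $F_0$ be the union of the small intervals that meet $E_k$ in an offending interval. Obtain $F_{j+1}$ from $F_j$ by deleting all dyadic subintervals in which $F_j$ has density less than $\eta/4$. Each step removes a proportion at most $\eta/4$, so $F_3\ne\emptyset$. Say that the points of $E_k\cap F_j$ have *rank* $j$.

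We pass to subsequences freely. Let $t_0$ have rank $j+1$, and let $L^{k-7}\le|\Lambda|\le L^{k+7}$. By construction,
$$\{\Lambda(t-t_0):t\text{ has rank }j\}\cap[-1,1]\ \text{ has a Hausdorff limit of positive measure}.\tag{15}$$

### 5.2. An Expansion of the Contracted Line

**Lemma 5.2.** *Let $t_0\in E_k$ and $|\log_L\Lambda_i-k|\le6$, with norms evaluated at $t_0$. Put $U=\{|t-t_0|\le L^{2/3}/\Lambda_i\}$. On $U$, the action $J_i$ varies by $o(1)$ and $\dot\Theta_i=\dot\Theta_i(t_0)(1+o(1))$, with $|\dot\Theta_i|\asymp\Lambda_i$. There is a function $s_i$ on $U$, with $|s_i^{(5)}|\le L^{0.1}(\Lambda_i/L)^3$, such that*
$$s(t)=s_i(t)+\frac{\rho(x_i(t))+o(1)}{L\,\dot\Theta_i(t_0)^2}\qquad(t\in U\cap E_k).\tag{16}$$

*Proof.* By Lemma 4.2(1), $\Lambda_l=\Lambda_iL^{l-i+O(\varepsilon_0\langle l\rangle)}$. A continuity argument with Lemma 4.2(2) gives
$$|z_l(t)-z_l(t_0)|\le2L^{2/3}\Lambda_l/\Lambda_i<L^{-\langle l\rangle/10}\qquad(l<i,\ t\in U).$$
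So all products ending by time $i$ are constant on $U$, up to a relative error $o(1)$. Also, $J_i$ varies by $O(L^{-1/3})$.

The vector $\dot z_{i-1}$ is expanded by at least $L^{1/2}$ in the next step. This forces $\dot J_{i-1}=o(\dot\Theta_{i-1})$. By (10), $\dot\Theta_i\sim2L\omega'(J_i)\dot J_i$, and so $|\dot\Theta_i|\asymp\Lambda_i$. The first assertions follow.

Next, for $l\le i$ and $1\le p\le6$,
$$|z_l^{(p)}|\le\Lambda_l(\Lambda_l/L)^{p-1}L^{C\varepsilon_0\langle l\rangle}\quad\text{on }U.\tag{17}$$
This follows by induction on $p$. For $p\ge2$, the chain rule gives
$$z_{j+1}^{(p)}=Df\,z_j^{(p)}+O\big(\Lambda_j^pL^{1+C\varepsilon_0\langle j\rangle}\big),\qquad z_0^{(p)}=0.$$
Transport to time $l$ multiplies the $j$-th error by at most $\Lambda_l\Lambda_j^{-1}L^{-1+C\varepsilon_0\langle j\rangle}$. The resulting bounds form a geometric sum, dominated by $j=l-1$.

For a function $h$ of $z_l$, let $s[h]=\partial_{e_2}(h\circ f^l)/\partial_{e_1}(h\circ f^l)$. Put $l_0=\lceil n/100\rceil$. For $l_0\le l<i$, choose $h_l\in\{\theta,LJ\}$ with $|\dot h_l|\asymp\Lambda_l$. Put $h_i=h_{i+1}=\Theta$ and $s_l=s[h_l]$. Since $f$ is symplectic,
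$$s_l-s_{l-1}=\frac{\{h_{l-1},h_l\circ f\}(z_{l-1})}{\dot h_{l-1}\dot h_l},\tag{18}$$
where the bracket is the Jacobian determinant in scaled coordinates.

By (17), for $l\le i$ the fifth derivative of (18) is at most $(\Lambda_l/L)^3L^{C\varepsilon_0\langle l\rangle}$. The derivatives of $f^{l_0}$ of order $p\le6$ are at most $L^{0.011np}$. So $|s_{l_0}^{(5)}|\le L^{n/8}$, which is smaller than $(\Lambda_i/L)^3$. Summing over $l$ gives the bound on $s_i^{(5)}$.

Let $t\in U\cap E_k$. The times $i$ and $i+1$ are regular at $t$ too. By (10) and (18),
$$s_{i+1}-s_i=\frac{2y_J+o(1)}{2L(y_\theta+o(1))\dot\Theta_i^2}=\frac{\rho(x_i)+o(1)}{L\dot\Theta_i^2}.$$
The kernel of $d\Theta_{i+1}$ is within $O(\Lambda_{i+1}^{-2})$ of $\ell(A_{0,i+1})$. By (11) and Lemma 4.2(1), that line is within $L^{C\varepsilon_0}\Lambda_{i+1}^{-2}$ of $\ell(A_{0,n})$. Both errors are $o(L^{-1}\Lambda_i^{-2})$. ∎

### 5.3. The Sign of the Twist

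Call a forward time $i$ and a backward time $j$ *matched* at $t_0$ if
$$|\log_L\Lambda_i-k|\le5,\qquad|\log_L(\tilde\Lambda_j/\Lambda_i)|\le0.6.$$
Let $(\theta,J)$, $(\tilde\theta,\tilde J)$ and $\kappa$ be the limits of $x_i$, $\tilde x_j$ and $\dot{\tilde\Theta}_j/\dot\Theta_i$ at $t_0$.

**Rank 1.** *If $t_0$ has rank $1$, then $\kappa$ is a non-zero rational number, and for all $\tau$*
$$\tilde\rho(\tilde\theta+\kappa\tau,\tilde J)=\kappa^2\rho(\theta+\tau,J)+\mathrm{const}.\tag{19}$$

By symmetry, assume $\tilde\Lambda_j\le\Lambda_i$. Then $\kappa$ is finite. Put $t=t_0+\tau/\dot{\tilde\Theta}_j$ with $|\tau|\le1$. Insert (16) and its backward version into (14), and multiply by $L\dot{\tilde\Theta}_j^2$. Replacing $s_i$ and $\tilde s_j$ by their Taylor polynomials of degree $4$ makes an error $O(L^{-0.1})$. So, for $t\in E_k$,
$$\tilde\rho(\tilde x_j(t))-\kappa^2\rho(x_i(t))=Q_L(\tau)+o(1),\qquad\deg Q_L\le4.$$
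By (15), the $Q_L$ converge to a polynomial $Q$, and the limiting identity holds on a set of positive measure. Its terms are meromorphic, so it holds for all real $\tau$. The second term is absent if $\kappa=0$.

The left side is a sum of periodic functions, so it is bounded along some sequence $\tau\to\infty$. Hence $Q$ is constant. By (9), $\tilde\rho$ is not constant, so $\kappa\ne0$. This gives (19). The non-constant function $\rho$ then has periods $1$ and $1/\kappa$, so $\kappa$ is rational.

**Rank 2.** *If $t_0$ has rank $2$ and $|\log_L\Lambda_i-k|\le3$, there is a non-zero rational $c$ such that, for all $\tau$,*
$$\tilde y_\theta(\tilde\theta+\kappa\tau,\tilde J)=c\,y_\theta(\theta+\tau,J).\tag{20}$$

Consider the points $t_0+\tau/\dot\Theta_i$ of rank $1$. At these points, $i+1$ and $j+1$ are matched. By (10), the new ratio tends to
$$\kappa\,\tilde y_\theta(\tilde\theta+\kappa\tau,\tilde J)/y_\theta(\theta+\tau,J).$$
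By the previous step and (15), this meromorphic function takes rational values at uncountably many $\tau$. It is therefore constant.

**Rank 3.** Let $t_0$ have rank $3$. Choose matched times with $|\log_L\Lambda_i-k|\le1$. This is possible because $\log_L\tilde\Lambda_l$ has increments $1+o(1)$ at regular times. Then (20) holds at $t_0$.

Pass to the times $i+1$ and $j+1$ at the points $t_0+\tau/\dot\Theta_i$ of rank $2$. The limiting ratio is $\kappa_1=\kappa c$, independently of $\tau$. The limiting actions $J_1(\tau)$ and $\tilde J_1(\tau)$ satisfy
$$\omega(J_1)=y(\theta+\tau,J),\qquad-\omega(\tilde J_1)=\tilde y(\tilde\theta+\kappa\tau,\tilde J).$$
Differentiate in $\tau$ and use (20). Since $\omega$ is monotone,
$$\kappa_1\frac{\tilde J_1'}{J_1'}=-\kappa_1^2\,\frac{\omega'(J_1)}{\omega'(\tilde J_1)}<0.\tag{21}$$

By (15), (19) and (20), there is a rational $c_1\neq0$ such that uncountably many $\tau$ admit a phase $\phi\in\mathbf R$ with
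$$\tilde\rho=\kappa_1^2\rho+\mathrm{const},\qquad\tilde y_\theta=c_1y_\theta.\tag{22}$$
Here the tilded functions are evaluated at $(\kappa_1\vartheta+\phi,\tilde J_1(\tau))$, the others are evaluated at $(\vartheta,J_1(\tau))$, and $\vartheta$ is arbitrary.

Multiply the two identities and differentiate in $\vartheta$. This gives
$$\tilde y_{\theta J}\equiv c_1\kappa_1\,y_{\theta J}\pmod{\mathbf R\,y_{\theta\theta}}.$$
One of the uncountably many pairs $(\tau,\phi)$ is a limit of the others. At that pair, difference quotients of the second identity in (22) give $(\alpha_1,\alpha_2)\ne0$ with
$$\alpha_1\big(\tilde J_1'\,\tilde y_{\theta J}-c_1J_1'\,y_{\theta J}\big)+\alpha_2\,\tilde y_{\theta\theta}=0.$$
Now $\tilde y_{\theta\theta}=c_1y_{\theta\theta}/\kappa_1\not\equiv0$, so $\alpha_1\ne0$. Therefore $(\kappa_1\tilde J_1'-J_1')\,y_{\theta J}$ is a constant multiple of $y_{\theta\theta}$. The coefficient is non-zero by (21), and this contradicts (9).

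The Claim and Proposition 5.1 follow. ∎

## 6. Induction on Scales

### 6.1. The Initial Scale

**Lemma 6.1.** *Let $\varphi\in L^2(\mu)$, and let $\bar\varphi$ be its mean on each band. Then*
$$\lim_{n\to\infty}\limsup_{L\to\infty}\Big\|\frac1n\sum_{j<n}\varphi(x_j)-\bar\varphi(x_0)\Big\|_2=0.$$

*Proof.* Let $\Pi$ denote the average over $\theta$. Put $\mathcal P\varphi=(\Pi\varphi)\circ S$ and $U\varphi=\varphi\circ\Phi^2S_L$. We first show that $U^j\to\mathcal P^j$ weakly for each $j$.

It suffices to take $\varphi$ continuous with compact support. We prove weak convergence along any sequence of graphs that converges in $C^1$ to an arc of a non-preserved circle. The case $j=0$ is clear. Away from the finitely many zeros of $y_\theta$, (10) cuts such a graph into pieces of length $O(1/L)$. Each piece is mapped, with distortion tending to $1$, to a graph of slope $O(1/L)$ over a full turn. For almost every point of the arc, the limiting image circle is again not preserved. Induction on $j$ and dominated convergence prove the assertion.

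A function fixed by the contraction $\mathcal P$ is fixed by both $\Pi$ and $S$. It is a function of $J$ on each disc. Since $\partial_\theta(J\circ S)\not\equiv0$ on a non-preserved circle, and likewise for $S^{-1}$, it is locally constant away from the barriers. So the fixed functions are those that are constant on bands. For such a function, weak convergence gives $\|U^j\varphi-\varphi\|_2\to0$.

If $\bar\varphi=0$, the squared norm in the statement tends to $n^{-2}\sum_{i,j<n}\langle\mathcal P^{|i-j|}\varphi,\varphi\rangle$. This tends to $0$ by the mean ergodic theorem. ∎

### 6.2. All Scales

**Proposition 6.2.** *Let $\sigma'>0$ be small, and let $\delta$ be small in terms of $\sigma'$. Choose $\chi$ as in section 4.1. Given $\tau>0$, there is $n_0$ such that the following holds for all large $L$. Outside a set of measure $\tau$, every interval that contains $0$ and has length at least $n_0$ satisfies $u\le\sigma'$.*

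*Proof.* A *scale* is a power of $2$ that is at least $n_0$. Here $n_0\ge n_1^2$ is itself a power of $2$.

**Gluing.** Suppose that $z_\beta\notin\mathcal X_n$ for all $n\ge\sqrt m$. Then, for an absolute constant $C_1\geq1$,
$$D(\alpha,\gamma)\le C_1\big(D(\alpha,\beta)+D(\beta,\gamma)+\sqrt m\big).\tag{23}$$
To see this, let $D_0=D(\alpha,\beta)+D(\beta,\gamma)$ and $n=\lceil D_0/\varepsilon_1+\sqrt m\rceil$. If one side is shorter than $n$, the loss is at most $2(n+D_0)$. Otherwise Lemma 4.1 bounds it by $n+1$.

Put
$$\varepsilon_2=\frac{\varepsilon_1}{100},\qquad\varepsilon_3=\frac{\varepsilon_2}{10C_1^2},\qquad A=\Big\lceil\frac{100KC_1^2}{\varepsilon_3}\Big\rceil,\qquad\sigma=8K\sigma'.$$
An interval is *slow* if $u>\varepsilon_3$. The *window* of a time $t$ at scale $m$ is $[t-Am,t+Am]$, divided into *blocks* of length $m$. A block is *heavy* if $u>\sigma$, and *light* otherwise.

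Given a scale $N$, call $t$ *exceptional* if one of the following holds.

- **(E1)** Some interval $I$ in its window at scale $n_0$ has $D(I)>\sum_I\chi(x_j)+\delta|I|$.
- **(E2)** Some interval $I\ni t$ with $|I|\ge n_0$ has $w(I)>2\delta|I|$.
- **(E3)** At some scale $m\le N/2K$, its window contains a time $\beta$ with $z_\beta\in\mathcal X_n$ for some $n\ge\sqrt m$.
- **(E4)** At some scale $m\le N/2K$, its window contains two heavy blocks, separated by at least $K$ blocks whose union has $u\le\varepsilon_2$.

Let $e_N$ be the probability that $0$ is exceptional. Let $p_N$ be the probability that some interval containing $0$, with length in $[n_0,N]$, has $u>\sigma'$.

**Step 1: $p_{2N}\le Ce_N/\delta$.**

Consider the window of a non-exceptional time at a scale $m\le N/2K$. By repeated use of (23), a run of light blocks has $D\le C(A)(\sigma m+\sqrt m)$. Take $\sigma$ small and $n_0$ large, so that such a run has $D+\sqrt m\le\varepsilon_3m$. If an interval $I$ is obtained from a subinterval $H$ by adding part of a light run at each end, then
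$$D(I)\le C_1^2\big(D(H)+2\varepsilon_3m\big).\tag{24}$$

(a) *In this window, every interval of length $2Km$ that lies between two heavy blocks is slow.*

Otherwise, take $K$ consecutive blocks inside it. Extend them on each side by light blocks until a heavy block is reached. By (24), the resulting interval has $u\le\varepsilon_2$. This is (E4).

Call $t$ *$m$-deep* if every interval of length $2Km$ in $[t-5Km,t+5Km]$ is slow.

(b) *A non-exceptional time $t$ is not $m$-deep at any scale $m\le N/2K$.*

Since (E1) and (E2) fail, every interval of length at least $n_0$ in the window at scale $n_0$ satisfies
$$u\le(4A+1)\delta\le\sigma'.\tag{25}$$
So $t$ is not $n_0$-deep. Suppose that $t$ is $2m$-deep. Then $[t-10Km,t-6Km]$ and $[t+6Km,t+10Km]$ are slow, and each contains a heavy block of length $m$. By (a), $t$ is $m$-deep. Induction proves (b).

(c) *In a slow interval $I$ with $n_0\le|I|\le2N$, an absolute positive proportion of the times are exceptional.*

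We may assume that $I$ contains a non-exceptional time $t$. By (25), $|I|>An_0$. Choose a scale with $|I|\le Am<2|I|$. Then $m\le N/2K$, and $I$ lies in the window of $t$. Let $H$ be the convex hull of the part of $I$ covered by heavy blocks. We have $D(H)\le|H|+2\delta|I|$, so (24) gives
$$|H|\ge\frac{\varepsilon_3}{2C_1^2}|I|\ge25Km.$$
By (a), the times of $H$ at distance at least $6Km$ from its ends are $m$-deep. By (b), they are exceptional.

Now suppose that, in every interval containing $0$, at most a proportion $\delta$ of the times are exceptional. By the maximal ergodic inequality, this fails with probability at most $Ce_N/\delta$. Let $I\ni0$ with $n_0\le|I|\le2N$.

Each slow subinterval of $I$ either has a definite proportion of exceptional times, or is shorter than $n_0$ and contains a non-exceptional time. In the second case, the mean of $\chi$ over it is at least $\varepsilon_3-\delta$, because (E1) fails. By Vitali's lemma and the failure of (E2) at $0$, the slow subintervals cover at most $C\delta|I|$ times.

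All other times are regular in $I$. Cut $I$ at these times. Each cut has loss $o(1)$, by Lemma 4.2(1). A single step next to a regular time has deficit $w_j+o(1)$. The remaining pieces have total length at most $C\delta|I|$, and the deficit of each is at most its length plus its weight. Hence $u(I)\le C\delta+o(1)$, with $C$ absolute. This is at most $\sigma'$ when $\delta$ is small, which completes Step 1.

**Step 2: the events (E1)–(E3) have total probability at most any given $\tau_0$, if $n_0$ and then $L$ are large.**

For (E3), Proposition 5.1 gives the bound $\sum_m(2Am+1)2^{1-\sqrt m}$.

For (E2), note that $w_0-\chi(x_0)\to0$ in $L^1$. By Lemma 6.1, the function $(w(0,n')/n'-\delta)_+$ is small in $L^1$ when $n'$ and then $L$ are large. Take $n_0\ge4n'$ and apply the maximal inequality to this function.

For (E1), fix $n_0$. With probability close to $1$, all steps of the window lie in a fixed compact subset of $G_0$ and have $w_j=\chi(x_j)+o(1)$. Then (10) gives $d(I)=|I|+o(1)$.

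**Step 3: the event (E4) has probability at most $C_G(p_N+L^{-n_0})^2$, provided that $p_N+L^{-n_0}$ is small in terms of $G$ and $\sigma$.**

In this step, $C_G$ may depend on $G$ and $\sigma$, but not on $n_0$, $N$ or $L$. Choose Lipschitz functions $\varphi(u_0,u_1)$ and $\psi(u)$, with values in $[0,1]$, such that:

- $\varphi=1$ if $u_0\ge\sigma$ and $u_1\le\varepsilon_1/20$;
- $\varphi=0$ if $u_0\le\sigma/2$ or $u_1\ge\varepsilon_1/10$;
- $\psi=1$ if $u\ge\sigma/4$, and $\psi=0$ if $u\le\sigma/8$.

Let $q_m$ be the expectation of $\varphi$ on two adjacent blocks of length $m$. The expectation of $\psi$ on one block is at most $p_N$.

In a configuration (E4), the first quarter of the separating interval contains a block with $u\le\varepsilon_1/20$. The first such block and its predecessor have $\varphi=1$. By Proposition 4.4, the probability of (E4) is at most
$$C_G(p_N+L^{-n_0})\sum_{m\le N/2K}(q_m+L^{-m}).$$
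It remains to show that $\sum q_m\le C_G(p_N+L^{-n_0})$.

Let $W=I_0\cup\dots\cup I_{2K-1}$ be a union of consecutive blocks of length $m$. With $h(u)=1-e^{-u}$, put
$$X(W)=h(u(W))-\frac1{2K}\sum_jh(u(I_j)).$$
By superadditivity and Jensen's inequality, $X\ge0$. By strict concavity and boundedness of $h$, there is $c=c(\sigma)>0$ with the following property. If $u(I_1)\le1$ and $X(W)<c$, then $u(W)$ and all the $u(I_j)$ are within $\sigma/8$ of $u(I_1)$.

Suppose that $\varphi>0$ on $(I_0,I_1)$. Then $u(W)>\sigma'$. If also $X(W)<c$, then $\psi=1$ on $I_{2K-1}$ and $u(I_1\cup\dots\cup I_{2K-2})\le\varepsilon_1$. A second use of Proposition 4.4 gives
$$q_m\le c^{-1}\,\mathbf E[X(W);\ u(W)>\sigma']+C_G(q_m+L^{-m})(p_N+L^{-m}).\tag{26}$$

Take a maximal dyadic subinterval $W'$ of $[0,N]$ that has length at least $n_0$ and $u>\sigma'$. The sum of $|W|X(W)$ over the dyadic $W\subset W'$ telescopes across the scales, and is at most $\log_2(2K)\,|W'|$. These intervals $W'$ are disjoint, and their expected total length is at most $Np_N$. By stationarity, the first terms in (26) sum over $m$ to at most $10p_N/c$.

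Sum (26) over the scales, and absorb the terms in $q_m$ into the left side. This completes Step 3.

**The recursion.** By (25), $p_{n_0}\le\tau_0$. As long as $p_N$ is small, the three steps give
$$p_{2N}\le C_2\big(\tau_0+(p_N+L^{-n_0})^2\big),$$
where $C_2\ge1$ is independent of $\tau_0$, $n_0$, $N$ and $L$. Choose $\tau_0$ small, then $n_0$ large, then $L$ large. By induction, $p_N\le2C_2\tau_0\le\tau$ at every scale. ∎

### 6.3. Ergodic Components

*Proof of Theorem 2.1.* By Proposition 6.2, the top exponent is at least $(1-\sigma')\log L$ outside a set of measure $\tau$. Its integral is at most $\log L+O(1)$. Since $\sigma'$ and $\tau$ are arbitrary, this proves the convergence in $L^1$.

Let $\mathcal R$ be the set of $x_0$ for which $0$ is regular in every interval that contains it. Long intervals are controlled by Proposition 6.2. Short intervals are controlled by (E1) and the maximal inequality for $\chi$. So, for large $L$,
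$$\mu(\Omega\setminus\mathcal R)\le C\delta,$$
with $C$ absolute. On $\mathcal R$, the exponent is at least $(1-\varepsilon_0)\log L$.

Next we show that, for a rectangle $R$, almost all of $\mathcal R\cap R$ lies in one ergodic component. This is a finite-time form of Hopf's argument [8]. If the assertion fails, there are a compactly supported continuous function $\varphi$, numbers $c_1<c_2$, and two subsets of $\mathcal R\cap R$ of positive measure on which the Birkhoff average of $\varphi$ is respectively less than $c_1$ and greater than $c_2$.

Let $E_1\subset\mathcal R\cap R$ be the set where the forward average over $n$ steps is less than $c_1$. Let $E_2\subset\mathcal R\cap R$ be the set where the backward average over $n$ steps is greater than $c_2$. By (13), $\mu(E_1^s\cap E_2^u)$ is bounded below as $n\to\infty$. By the shadowing in Lemma 4.3, the two averages differ by at least $(c_2-c_1)/2$ on this set. This is impossible, because they converge almost everywhere to the same limit.

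Finally, choose rectangles $R_1,\dots,R_k$ in the band $B$ that cover all but an arbitrarily small part of it. Only then choose $\delta$, so small that $\mu(\Omega\setminus\mathcal R)<\frac14\min_j\mu(R_j)$. Let $\mathcal C$ be the component that contains almost all of $\mathcal R\cap R_1$. The function
$$1_{R_j}/\mu(R_j)-1_{R_1}/\mu(R_1)$$
has mean zero on each band. By Lemma 6.1, its integral over the invariant set $\mathcal C$ tends to $0$. Thus $\mathcal C$ occupies more than half of $R_j$ for large $L$. It therefore meets $\mathcal R\cap R_j$ in positive measure, and so contains almost all of that set.

The uncovered part of $B$ and the number $\delta$ are arbitrarily small. Since $\Phi$ preserves bands and area, the conclusion passes from the coordinate $x_0$ to $z_0$. ∎

## 7. Conclusion

Near the infinite temperature limit, the twist of the thermostated free particle has two opposite effects. With a periodic potential, it produces the invariant tori of [2, 3]. Between exponential walls, it produces a chaotic sea that carries asymptotically all of the Gibbs measure.

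Theorem 1.1 does not assert ergodicity at any finite temperature. The complement of $\mathcal C_T$ may contain islands, and the proof gives no effective rate of convergence. It is also undecided whether an exponential wall ever preserves a circle. If it never does, Theorem 1.1 holds for all masses and rates.

The harmonic oscillator has no long free flight, and the positivity of its metric entropy is not settled here. Neither is the corresponding problem with several degrees of freedom.

## References

1. M. Biskamp, *Pesin's formula for random dynamical systems on $\mathbf R^d$*, arXiv:1201.1191.
2. L. T. Butler, *Invariant tori for the Nosé thermostat near the high-temperature limit*, arXiv:1702.02238.
3. L. T. Butler, *Nosé-thermostated mechanical systems on the $n$-torus*, arXiv:1708.09104.
4. L. T. Butler, *Invariant tori for a class of singly thermostated hamiltonians*, arXiv:1806.10198.
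5. L. T. Butler, *Horseshoes for singly thermostated hamiltonians*, arXiv:1909.02995.
6. L. T. Butler, *Invariant tori for multi-dimensional integrable hamiltonians coupled to a single thermostat*, arXiv:2107.06830.
7. R. Castelli, *A study of the apsidal angle and a proof of monotonicity in the logarithmic potential case*, arXiv:1309.1594.
8. E. Hopf, *Statistik der geodätischen Linien in Mannigfaltigkeiten negativer Krümmung*, Ber. Verh. Sächs. Akad. Wiss. Leipzig **91** (1939), 261–304.
9. W. G. Hoover, *Canonical dynamics: equilibrium phase-space distributions*, Phys. Rev. A **31** (1985), 1695–1697.
10. F. Legoll, M. Luskin and R. Moeckel, *Non-ergodicity of the Nosé–Hoover thermostatted harmonic oscillator*, Arch. Ration. Mech. Anal. **184** (2007), 449–463.
11. F. Legoll, M. Luskin and R. Moeckel, *Non-ergodicity of Nosé–Hoover dynamics*, Nonlinearity **22** (2009), 1673–1694.
12. S. Nosé, *A unified formulation of the constant temperature molecular dynamics methods*, J. Chem. Phys. **81** (1984), 511–519.
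13. OpenAI, *Positive metric entropy for the standard map at large parameters*, preprint, 23 September 2026, github.com/openai/math.
14. H. A. Posch, W. G. Hoover and F. J. Vesely, *Canonical dynamics of the Nosé oscillator: stability, order, and chaos*, Phys. Rev. A **33** (1986), 4253–4265.
15. S. Slijepčević, *Positivity of metric entropy of the standard map at large parameters*, arXiv:2611.09361.
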